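# The stable cohomology of the space of smooth hypersurfaces with level structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a level structure does not change the rational cohomology of the space of smooth hypersurfaces in projective space. This holds in a range of degrees which tends to infinity with the degree of the hypersurfaces and is independent of the level. As a consequence, scanning computes the stable rational cohomology of each component of the moduli space of maps from $n$-dimensional hypersurfaces to $K(\Pi,n)$, for $\Pi$ a finite abelian group. The proof passes through an analogous theorem for discriminant complements of Brieskorn–Pham singularities.

## 1. Introduction

Let $n\ge1$, and let $U_d$ be the space of complex forms $s$ of degree $d$ in $n+2$ variables whose vanishing locus $V(s)\subset\mathbb P^{n+1}$ is smooth. For $\ell\ge2$, let $U_d[\ell]\to U_d$ be the finite Galois cover given by the kernel of the monodromy action on $H^n(V(s);\mathbb Z/\ell)$. It parameterises smooth hypersurfaces with a level $\ell$ structure (compare [JL]). Write $\mathbb H$ for the local system of primitive middle cohomology with complex coefficients.

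**Theorem A.** *Let $n\ge1$ and $k,u\ge0$. There is an integer $d_0=d_0(n,k,u)$ such that, for all $d\ge d_0$ and all $\ell\ge2$, the map*
$$H^k(U_d;\mathbb H^{\otimes u})\longrightarrow H^k(U_d[\ell];\mathbb H^{\otimes u})$$
*is an isomorphism.*

Together with Tommasi's computation of the stable cohomology of $U_d$ [Tom], this gives
$$H^k(U_d[\ell];\mathbb Q)\cong H^k(\mathrm{GL}_{n+2}(\mathbb C);\mathbb Q)\qquad\text{for } d\gg k\text{ and every }\ell .$$

Results of this kind are known for arithmetic groups by Borel [Bor], for mapping class groups by Putman [Put], and for Hurwitz spaces by Landesman and Levy [LL]. For mapping class groups, see also the recent results on algebraic coefficients [MPPRW] and on Torelli groups [Gai]. For hypersurfaces we know of no earlier result, even when $k=1$.

The existing tools for $U_d$ are Vassiliev's method [Vas, Tom, Aum22, AD] and Aumonier's use of Goodwillie calculus [Aum26]. They handle coefficients built from a bounded number of marked points, and a level structure is not of this form. Arguments for mapping class groups do not apply directly either: no analogue of the curve complex is known to be highly connected here, and the monodromy representation of $\pi_1(U_d)$ has a large kernel [CT].

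We deduce Theorem A from a local statement. For $\mathbf a=(a_0,\dots,a_n)$, let $B_{\mathbf a}$ be the complement of the discriminant in the versal deformation of $x_0^{a_0}+\dots+x_n^{a_n}$, and let $H_{\mathbf a}$ be its Milnor lattice. Let $G_{\mathbf a}$ be the finite quotient of $\pi_1(B_{\mathbf a})$ by the loops whose variation operator vanishes modulo $\ell$. A *twist of degree $\le u$* is a finite-dimensional complex local system whose composition factors occur in the systems $H_{\mathbf a}^{\otimes v}\otimes\mathbb C$ with $v\le u$.

**Theorem B.** *Let $n\ge1$ and $k,u\ge0$. If all the exponents $a_j$ are large enough in terms of $n,k,u$, then*
$$H^k(B_{\mathbf a};\mathbb V\otimes L)=0$$
*for every $\ell$, every complex representation $\mathbb V$ of $G_{\mathbf a}$ without nonzero invariants, and every twist $L$ of degree $\le u$.*

There are two main ideas. First, every class is detected on a singularity of bounded size. In homological stability this step usually relies on a highly connected arc complex [HW]. Here the connectivity comes from the perversity of the direct image of a local system across the discriminant.

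Second, we enlarge the bounded family by creating many new singular points, each of which moves freely along a pencil. Their configuration space has no low-degree homology with coefficients for which most of the points have nontrivial monodromy. Monodromy commuting with the bounded family moves every nontrivial character into that position. This forces the deck group to act trivially.

Several ingredients have precedents. The use of commuting monodromy follows Putman [Put]. The averaged cones in §3.2 are modelled on those of [LMM]. Lönne [Lön] used Brieskorn–Pham singularities to study $\pi_1(U_d)$, and Lemma 4.2 is related to Schnell's tube mapping [Sch].

### 1.1. Motivations and applications

**1.1.1. Maps to Eilenberg–MacLane spaces.** Let $\mathcal M(\mathcal O(d);Y)$ be the space of pairs consisting of $s\in U_d$ and a continuous map $V(s)\to Y$. Aumonier [Aum26] defines a scanning map from it to a section space, and proves that it is a homology isomorphism in a range when $Y$ is $2n$-connected. Theorem A reaches targets which are only $(n-1)$-connected. For these, the monodromy permutes the components of the mapping spaces through large finite groups.

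**Corollary 1.1.** *Let $Y=K(\Pi,n)$ with $\Pi$ finite abelian. If $d$ is large in terms of $n$ and $k$, then the scanning map induces an isomorphism on $H_k(-;\mathbb Q)$ from each component of $\mathcal M(\mathcal O(d);Y)$ to the component that it hits.*

*Proof.* The components of $\mathrm{Map}(V(s),Y)$ are indexed by $H^n(V(s);\Pi)$ and have finite homotopy groups. Each component of $\mathcal M(\mathcal O(d);Y)$ therefore has the rational homology of a cover of $U_d$ dominated by $U_d[|\Pi|]$. By Theorem A, this is the homology of $U_d$ in degree $k$.

The bundle of [Aum26] has fibre $S^1*(S^{2n+1}\times Y)$, and $Y\to *$ induces a rational equivalence from this simply connected space to $S^{2n+3}$. So each component of its section space is rationally equivalent to $\Gamma(S(J^1\mathcal O(d)))$. We conclude by naturality of scanning and the h-principle [Aum22, Corollary 8.1]. ∎

**1.1.2. Point counts.** For $n=1$, the following statement governs the $\ell$-torsion in class groups of smooth plane curves. Chebotarev's theorem alone gives the error term $O(q^{-1/2})$.

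**Corollary 1.2.** *Fix $\ell$, and fix $d$ large in terms of $n$ and $k$. Outside finitely many characteristics, the Frobenius classes modulo $\ell$ of smooth hypersurfaces over $\mathbb F_q$ are equidistributed in their coset of the geometric monodromy group, with error $O_{n,d,\ell}(q^{-(k+1)/2})$.*

*Proof.* For a nontrivial irreducible representation $\mathbb V$ of the geometric monodromy group, $H^i(U_d;\mathbb V)=0$ for $i\le k$. By generic base change, the same holds in almost all characteristics. Apply Poincaré duality, the trace formula and Deligne's bounds [Del]. ∎

### 1.2. Outline

Section 2 collects facts about singularities and their monodromy groups. Section 3 reduces Theorem B to a singularity of bounded size, and Section 4 completes its proof. Theorem A is proved in Section 5.

### Shortcomings

The bound $d_0$ produced by the proof grows very quickly with $k$, and we do not obtain a linear range. The coefficients have characteristic zero throughout. We treat hypersurfaces in projective space only.

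## 2. Discriminant complements of singularities

### 2.1. Recollections

We refer to [AGV, Ebe19] for this subsection. Let $f$ be a multi-germ of a hypersurface in $\mathbb C^{n+1}$ with isolated singularities. Write $B(f)$ for the complement of the discriminant in a small ball in the base of a versal deformation. It is the product of the corresponding spaces for the singular points. Any two versal deformations embed in a third, so $B(f)$ is well defined up to homotopy and natural for isomorphisms of germs.

By openness of versality, a nearby multi-germ $f'$ gives a map $B(f')\to B(f)$. The Milnor lattice $H(f')$ is then a direct summand of $H(f)$, compatibly with the variation operators $\mathrm{Var}_\gamma\colon H^*\to H$ of loops $\gamma$.

Put $f_{\mathbf a}=\sum x_j^{a_j}$ and give $x_j$ the weight $1/a_j$. Let $\Lambda_{\mathbf a}$ be the affine space of polynomials obtained from $f_{\mathbf a}$ by adding terms of weight $<1$. A $\mathbb C^\times$-action contracts $\Lambda_{\mathbf a}$ to $f_{\mathbf a}$. Hence the subspace $\Lambda^\circ_{\mathbf a}$ of polynomials with smooth zero locus maps to $B_{\mathbf a}$, and $H_{\mathbf a}$ pulls back to the middle homology of the affine hypersurface.

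Let $\mathbf c\le\mathbf a$. A generic deformation of $f_{\mathbf a}$ inside the ideal $(x_0^{c_0},\dots,x_n^{c_n})$ has a single singular point, which is isomorphic to $f_{\mathbf c}$. These deformations form a connected set. They therefore define a *standard map* $B_{\mathbf c}\to B_{\mathbf a}$, unique up to homotopy and automorphisms of the source. Composites of standard maps are standard.

Now single out any one of the variables, call it $y$, and write
$$f_{\mathbf a}=y^e+g(x),\qquad K=H(g),\qquad \mu=\operatorname{rank}K.$$
When $g$ is fixed we write $B_e$, $H_e$, $G_e$. If $h(y)$ is a monic polynomial near $y^e$ with root multiplicities $e_1,e_2,\dots$, then $B(h+g)\simeq\prod B_{e_i}$. The family of multi-germs is locally analytically trivial as long as the multiplicities are constant.

Suppose that $h$ has simple roots, and choose a tree in $\mathbb C$ having the roots as its vertices. By the Sebastiani–Thom theorem, $H_e$ is a direct sum of copies of $K$ indexed by the edges. Collapsing a subtree gives the sublattice spanned by its edges.

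In particular, take real roots and number them $1,\dots,e$. Each interval $I\subset[1,e]$ gives a space $B[I]\simeq B_{|I|}$, a lattice $H[I]$ and a group $G[I]$. For disjoint intervals there is a map $B[I]\times B[J]\to B_e$. We use two consequences of Gabrielov's description of $H_e$ [Gab].

- **(G1)** Consecutive edges are paired by the Seifert form of $g$, which is perfect, and edges further apart are orthogonal. Hence the intersection form on $H_e$ has corank at most $\mu$ modulo every prime.
- **(G2)** There is a distinguished basis whose elements lie in the summands $H[j,j+1]$. Hence $G_e$ is generated by the groups $G[j,j+1]$.

### 2.2. Quadratic modules

Both main theorems for $2\ell$ imply them for $\ell$. We therefore assume that $\ell$ is even, and put $R=\mathbb Z/\ell$.

A *quadratic module* is a finite free $R$-module with a $(-1)^n$-symmetric form and a quadratic refinement $q$. For $n$ even, $q$ takes values in $R$ and $\langle v,v\rangle=2q(v)$. For $n$ odd, the form is alternating and $q$ takes values in $\mathbb Z/2$. Milnor lattices carry such a structure, with $q$ equal to a fixed sign on all vanishing cycles.

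Let $H$ be a direct summand of a nondegenerate quadratic module $A$. We use the following terminology.

- A tuple $\xi\in A^t$ is *independent on $H$* if pairing with $\xi$ maps $H$ onto $R^t$.
- A *root* of $H$ is a vector $v\in H$ which is independent on $H$ and has the same value of $q$ as a vanishing cycle.
- $G(H)\subset\mathrm{Aut}(A)$ is the group generated by the Picard–Lefschetz transformations $T_v$ in the roots of $H$.
- $H$ is *large* if it contains a hyperbolic summand of rank $10$. This holds if the form has rank at least $12$ modulo every prime dividing $\ell$.

If $q(w)=0=\langle w,\gamma\rangle$, the *Eichler transformation* is
$$E(w,\gamma)x=x+\langle x,w\rangle\gamma-\langle\gamma,x\rangle w-q(\gamma)\langle x,w\rangle w.$$
When $n$ is odd, $q(\gamma)$ stands for any lift to $R$.

**Lemma 2.1.** *Let $H$ be large.*

1. *$G(H)$ contains $E(w,\gamma)$ whenever $w,\gamma\in H$ and $w$ is independent on $H$.*
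2. *Let $\xi,\xi'\in A^t$ be independent on $H$ and congruent modulo $H$, with the same pairings and values of $q$. If $t=1$, or if $H\cap\xi^\perp$ is large, then they lie in the same $G(H)$-orbit.*
3. *$G(H)=\{\alpha\in G(A)\mid(\alpha-1)A\subset H\}$.*

*Proof.* (1) Complete $w$ to a hyperbolic plane in $H$. The orthogonal complement of this plane is spanned by its roots. For such a root $\gamma$, the product $T_\gamma^{-1}T_{\gamma+w}$ is an Eichler transformation $E(w,\pm\gamma)$. These generate all the $E(w,\gamma)$; when $n$ is odd, commutators account for the choice of lift.

(2) For $t=1$ this is Eichler's criterion, whose proof we recall. Fix three orthogonal hyperbolic pairs $(e_i,f_i)$ in $H$. Working in each local factor of $R$, the transformations $E(e_i,\gamma)$ and $E(f_i,\gamma)$ move $\xi$ and $\xi'$ to vectors with $e_1$-coordinate $1$. Next, $E(f_1,\gamma)$ changes the component orthogonal to $e_1,f_1$ by an arbitrary element of $H\cap\langle e_1,f_1\rangle^\perp$. The $f_1$-coordinate is then determined by $q$, up to an even number when $n$ is odd, which $E(f_1,0)$ absorbs. For general $t$, match the first vectors and continue with $H\cap\xi_1^\perp$.

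(3) Let $N\subset H$ be hyperbolic of rank $10$. Choose $\xi$ independent on $H$ with $H\cap\xi^\perp=N$. Given $\alpha$ in the right-hand side, (2) lets us assume that $\alpha\xi=\xi$. Then $(\alpha-1)A\subset N$, so $\alpha\in\mathrm{Aut}(N)$.

Enlarge $A$ so that $N^\perp$ is hyperbolic. Let $EU$ denote the normal subgroup generated by Eichler transformations with $w$ unimodular. All roots are conjugate under it, so $G(A)\subset EU(A)\langle T_\delta\rangle$ for a root $\delta\in N$. Injective stability for quadratic $K_1$ of a semilocal ring [BPT] gives $\mathrm{Aut}(N)\cap EU(A)=EU(N)$. This group lies in $G(N)$ by (1). ∎

Embed $H_{\mathbf a}\otimes R$ as a direct summand in a nondegenerate module $A$. A loop $\gamma$ acts on $A$ by $x\mapsto x+\mathrm{Var}_\gamma\langle x,-\rangle$, and this identifies $G_{\mathbf a}$ with a subgroup of $\mathrm{Aut}(A)$.

**Proposition 2.2.** *There is $a_*=a_*(n)$ such that $G_{\mathbf a}=G(H_{\mathbf a}\otimes R)$ whenever all exponents are at least $a_*$.*

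*Proof.* For large exponents, the theorems of Ebeling ($n$ even) and Janssen ($n$ odd) state that the vanishing cycles are exactly the vectors $v\in H_{\mathbf a}$ with the correct value of $q$ and with $\langle v,H_{\mathbf a}\rangle=\mathbb Z$ [Ebe84, Jan, Ebe19].

The lattice also contains a hyperbolic summand of rank $10$ over $\mathbb Z$. Indeed, it contains the unimodular lattice of a singularity with large pairwise coprime exponents, and for $n$ even both indices of inertia of that lattice are large [Bri].

The Eichler transformations used in Lemma 2.1(2) can thus be lifted to integral isometries. So every root modulo $\ell$ lifts to a vanishing cycle. ∎

For such exponents, the monodromy is also Zariski dense in the symplectic or orthogonal group of $(H_{\mathbf a}/\mathrm{rad})\otimes\mathbb C$ [Del, §4.4]. Twists of degree $\le u$ are closed under duals and under restriction along standard maps.

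## 3. Descending to a bounded singularity

### 3.1. A cube of discriminant complements

Fix $g$ and $m<e$, and choose distinct complex numbers $\zeta_1,\dots,\zeta_m$ of modulus one. Consider the deformation
$$y^{e-m}\prod_{j=1}^m(y-\varepsilon_j)+g,\qquad\varepsilon\in\mathbb C^m,$$
and restrict it to the orthant $\prod_j\mathbb R_{\ge0}\zeta_j$. On the face where $\varepsilon_j\ne0$ exactly for $j\in S$, we obtain a space $B_S\simeq B_{e-|S|}$, with lattice $H_S$ and group $G_S$. These spaces form a cube of standard maps.

For a cube of cochain complexes $\mathcal C(S)$, write $\operatorname{tot}\mathcal C$ for the total complex, in which $\mathcal C(S)$ is shifted up by $|S|$.

**Lemma 3.1.** *For any finite-dimensional local system $F$ on $B_e$, the complex $\operatorname{tot}C^*(B_S;F)$ has no cohomology in degrees $<m/2$.*

*Proof.* Let $j$ be the inclusion of $B_e$ into the base of the versal deformation, and let $\mathcal K$ be the pullback of $Rj_*F$ to $\mathbb C^m$. It is constructible for the arrangement of hyperplanes $\varepsilon_i=0$ and $\varepsilon_i=\varepsilon_{i'}$. We extend it from a neighbourhood of the origin by homogeneity.

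The complex $Rj_*F$, shifted by the dimension of the base, is perverse. Restricting to a hypersurface lowers the perverse degree by at most one [BBD, §4.1]. Applying this to the graph of the map from $\mathbb C^m$ to the base gives $\mathcal K[m]\in{}^pD^{\ge0}$.

Let $\Delta$ be the simplex in the orthant with one vertex on each coordinate ray. Covering $\Delta$ by the open stars of its vertices shows that the total complex computes $H^*(\mathbb C^m,\Delta;\mathcal K)$.

A flat of the arrangement which misses $\Delta$ must involve every coordinate in one of its equations. It therefore has codimension at least $m/2$.

Now choose a generic smooth, proper, strictly convex function, one of whose sublevel sets is a small neighbourhood of $\Delta$. It has at most one critical point on each stratum, and this point is a minimum. The critical points outside the neighbourhood lie on flats missing $\Delta$. By the perversity estimate, the normal Morse data at a stratum of codimension $b$ lie in degrees $\ge b$. The lemma follows from stratified Morse theory [GM], by shrinking the neighbourhood to $\Delta$. ∎

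### 3.2. The cube of invariants

**Lemma 3.2.** *For every $\kappa$ there are $m_0$ and $e_0$, independent of $\ell$ and $g$, with the following property. If $m\ge m_0$, $e-m\ge e_0$ and the exponents of $g$ are at least $a_*$, then for every representation $\mathbb V$ of $G_e$ the complex $\operatorname{tot}\mathbb V^{G_S}$ has no cohomology in degrees $\le\kappa$.*

*Proof.* Put $H=H_e\otimes R\subset A$. Choose a tree with one edge along each of the $m$ rays, so that $H_S$ is obtained from $H$ by omitting the edges indexed by $S$. Choose $\xi_j\in A^\mu$ representing the coordinates of the $j$th edge. By Lemma 2.1(3) and Proposition 2.2, $G_S$ is the stabiliser of $(\xi_j)_{j\in S}$.

A *vertex of type $j$* is a tuple in $A^\mu$ which is independent on $H$, is congruent to $\xi_j$ modulo $H$, and has the same pairings and values of $q$ as $\xi_j$. Vertices of types $i\ne j$ are *adjacent* if their mutual pairings are those of $\xi_i$ and $\xi_j$. A family of vertices is *independent* if its concatenation is independent on $H$.

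By Lemma 2.1(2), $G_e/G_S$ is the set of independent, pairwise adjacent families indexed by $S$. These families form a simplicial complex. The total complex in the statement is $\mathrm{Hom}_{G_e}(-,\mathbb V)$ applied to its augmented chains. It therefore suffices to prove that its reduced rational homology vanishes in dimensions $<\kappa$.

Fix $t$, let $e\gg t$, and let $F$ be an independent family of at most $t$ vertices, none of type $j$. We need two facts.

*(i) There is a vertex $\eta$ of type $j$ which is adjacent to all of $F$ and independent from it.* Add elements of $H$ to $\xi_j$ to obtain the required pairings with $F$. By (G1), $H$ contains a hyperbolic summand of rank $2\mu$ orthogonal to $F$ and to this tuple. Adding suitable vectors from that summand corrects the internal pairings and the values of $q$, and ensures independence.

*(ii) Choose such an $\eta$ uniformly at random, and let $F'\supset F$ be an independent family of at most $t$ vertices. The probability that $F'\cup\{\eta\}$ is not independent is at most $\sum_{p\mid\ell}p^{(t+1)\mu-e\mu/2}$.* Indeed, failure means that, for some prime $p\mid\ell$, a nonzero linear combination of the entries of $\eta$ gives a functional on $H/p$ in the span of $F'$. There are fewer than $p^\mu$ combinations, and the span has at most $p^{t\mu}$ elements. Each combination is equidistributed on orbits of $G(H\cap F^\perp)$. By Lemma 2.1(2) and (G1), each such orbit contains at least $p^{e\mu/2}$ functionals. The resulting bound tends to zero with $e$, uniformly in $\ell$ and $\mu$.

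Now reserve distinct types $t_{-1},\dots,t_{\kappa-1}$ at random. For each simplex $\sigma$ of dimension $<\kappa$, including the empty one, choose by induction a uniformly random vertex $v_\sigma$ of type $t_{\dim\sigma}$ which is adjacent to, and independent from,
$$F_\sigma=\sigma\cup\{v_\tau\mid\tau\subsetneq\sigma\}.$$
Leave $v_\sigma$ undefined if $F_\sigma$ is undefined or dependent, or if $\sigma$ uses a reserved type. Call $\sigma$ *good* if $v_\sigma$ is defined. Faces of good simplices are good. By (ii), the probability that a given $\sigma$ is not good is as small as we like once $m$ and $e$ are large.

Put $c(\sigma)=v_\sigma*(\sigma-c(\partial\sigma))$ for good $\sigma$, and $c(\sigma)=0$ otherwise. Then $\partial c(\sigma)+c(\partial\sigma)=\sigma$ for good $\sigma$, and the $\ell^1$-norm of $c(\sigma)$ is bounded in terms of $\kappa$. The expectation $\bar c$ therefore satisfies
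$$\|\partial\bar c+\bar c\partial-\mathrm{id}\|_1<1$$
in dimensions $<\kappa$. So $\partial\bar c+\bar c\partial$ is injective there. It sends cycles to boundaries, and a dimension count shows that every cycle is a boundary. ∎

### 3.3. Conclusion

**Proposition 3.3.** *Fix $k,u$, and assume Theorem B in degrees $<k$. There is an integer $c$, independent of $\ell$, with the following property. For $\mathbf a\ge\mathbf c=(c,\dots,c)$, and for $\mathbb V$ and $L$ as in Theorem B, the restriction*
$$H^k(B_{\mathbf a};\mathbb V\otimes L)\longrightarrow H^k(B_{\mathbf c};\mathbb V\otimes L)$$
*is injective.*

*Proof.* Take $\kappa=k+1$ and $m=m_0+2k+4$. Choose $c$ so large that Lemma 3.2 and the inductive hypothesis apply to all the spaces $B_S$ below. We may lower one exponent at a time. It then suffices to show that
$$H^k(B_e;\mathbb V\otimes L)\longrightarrow H^k\big(B_{e-1};(\mathbb V/\mathbb V^{G_{e-1}})\otimes L\big)$$
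is injective for $e>c$, since the new coefficient system again has no invariants.

Consider the exact sequence of cubes $\mathcal C'\to\mathcal C\to\mathcal C''$, where
$$\mathcal C'(S)=\mathbb V^{G_S}\otimes C^*(B_S;L),\qquad \mathcal C(S)=C^*(B_S;\mathbb V\otimes L).$$
By Lemma 3.1, $\operatorname{tot}\mathcal C$ has no cohomology in degree $k$.

In each direction of the cube, factor the tensor product of two maps as a composite of two maps. This gives a filtration of $\operatorname{tot}\mathcal C'$ with graded pieces
$$\operatorname{tot}_{S\subset T}C^*(B_S;L)\ \otimes\ \operatorname{tot}_{S\supset T}\mathbb V^{G_S},\qquad T\subset\{1,\dots,m\},$$
where the second factor starts in degree $0$. By Lemma 3.1, the first factor has cohomology in degrees $\ge|T|/2$. If $|T|\le2k+4$, then by Lemma 3.2 the second has cohomology in degrees $\ge k+2$. So $H^{k+1}(\operatorname{tot}\mathcal C')=0$, and hence $H^k(\operatorname{tot}\mathcal C'')=0$.

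By the inductive hypothesis, each $\mathcal C''(S)=C^*(B_S;(\mathbb V/\mathbb V^{G_S})\otimes L)$ has no cohomology below degree $k$. It follows that $H^k\mathcal C''(\varnothing)$ injects into $\bigoplus_jH^k\mathcal C''(\{j\})$. The $m$ maps involved are standard, so they all have the same kernel. ∎

## 4. Moving singular points

### 4.1. Conventions and notation

Fix $k,u$ and an integer $c\ge a_*$, and put $\mathbf c=(c,\dots,c)$. Let $L$ be a twist of degree $\le u$ on the largest space under consideration, and put
$$M_{\mathbf a}=H_k(B_{\mathbf a};\mathbb C[G_{\mathbf a}]\otimes L).$$
This is the homology of the level $\ell$ cover, and $G_{\mathbf a}$ acts on it by deck transformations. Our goal is to show that the image of $M_{\mathbf c}$ in $M_{\mathbf d}$ is fixed by $G_{\mathbf d}$ when $\mathbf d$ is large.

**Lemma 4.1.** *Let $I,J\subset[1,e]$ be disjoint intervals, with $|J|\ge\max(a_*,u+3)$ and the exponents of $g$ at least $a_*$. Then $G[J]$ fixes every class in $M_e$ coming from the level $\ell$ cover of $B[I]$.*

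*Proof.* Let $z$ be a class on that cover, and let $\gamma\in\pi_1B[J]$. The map $B[I]\times B[J]\to B_e$ shows that two operations agree on the image of $z$: the deck transformation defined by $\gamma^{-1}$, and the action of $\gamma$ on the coefficients $L$.

The span of these images is therefore a representation of $\pi_1B[J]$ with finite image, whose composition factors occur in $L$. By Zariski density, an irreducible such representation is trivial or is the determinant of an orthogonal group. The determinant does not occur in tensor powers of exponent $\le u$, because $H[J]/\mathrm{rad}$ has rank greater than $u$. ∎

### 4.2. Construction

Choose distinct odd primes $a_0,\dots,a_n>(n+1)c$, and write $f_{\mathbf a}=y^{a_0}+g(x)$. We view $\varphi\in\Lambda_{\mathbf a}$ as a family $y\mapsto\varphi(y)$ of deformations of $g$. Let $S(\varphi)\subset\mathbb C$ be the finite set of $y$ for which $V(\varphi(y))$ is singular. A *block* of $\varphi$ is a disc containing exactly $\mu$ nodal fibres, whose vanishing cycles form a distinguished basis of $K$.

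There is an $f_0\in\Lambda_{\mathbf a}\cap(y^c,x_1^c,\dots,x_n^c)$ such that:

1. its only singular point is the origin, where it is isomorphic to $f_{\mathbf c}$;
2. it has a block;
3. if $n=1$, every polynomial $f_0(y)$ has a simple root.

To find it, start from $f_{\mathbf a}+y^c\lambda(x)+My^c(y-1)$, with $\lambda$ a generic linear form and $M\gg0$. In the coordinate $t=M(y-1)$ this is close to $g+\lambda+1+t$, so it has a block. A small generic perturbation inside the ideal gives (1). It also gives (3), since polynomials without a simple root have codimension at least $2$.

Using the $\mathbb C^\times$-action, take $f_0$ close to $f_{\mathbf a}$. Let $B'$ be the complement of the discriminant in a small ball around $f_0$ in $\Lambda_{\mathbf a}$. Properties (2) and (3) hold throughout this ball. Since $a_j>(n+1)c$, the space $\Lambda_{\mathbf a}$ is a versal deformation of $f_0$. So $B'\simeq B_{\mathbf c}$, and $B'\to B_{\mathbf a}$ is a standard map.

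Put
$$N=a_1\cdots a_n,\qquad r=2k+u+2,\qquad e=a_0+rN,\qquad \mathbf e=(e,a_1,\dots,a_n),$$
and define
$$X=\{(\varphi,y_1,\dots,y_r)\mid\varphi\in B',\ \text{the } y_j\in\mathbb C-S(\varphi)\text{ are distinct}\}.$$
To a point of $X$ we associate the polynomial
$$F(y,x)=\varpi^N\,\varphi\big(y,\ x_1\varpi^{-N/a_1},\dots,x_n\varpi^{-N/a_n}\big),\qquad\varpi=\prod_j(y-y_j).$$
Comparing weights shows that $F\in\Lambda_{\mathbf e}$.

Away from the fibres over the $y_j$, the hypersurface $V(F)$ is isomorphic to $V(\varphi)$. Its only singular points are the $(y_j,0)$. In the coordinates $(\varpi,x)$, each of these is semi-quasihomogeneous with the weights of $y^N+g$. Its principal part depends only on $\varphi(y_j)$, and has an isolated singularity because $y_j\notin S(\varphi)$.

The Milnor numbers are thus constant on $X$. So $F+\epsilon$ has smooth zero locus for a small continuous function $\epsilon>0$, and we obtain a map
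$$X\longrightarrow\Lambda^\circ_{\mathbf e}\longrightarrow B_{\mathbf e}.$$

Up to homotopy, $V(F)$ is obtained from $V(\varphi)$ by coning off the fibres $V(\varphi(y_j))$. Hence there are exact sequences of local systems on $X$:
$$0\to C\to H_{\mathbf e}\to E\to0,\qquad 0\to H\to E\xrightarrow{\ (\partial_j)\ }\bigoplus_jK_j\to0.\tag{4.1}$$
Here $C=\bigoplus C_j$ is the sum of the Milnor lattices of the singular points, and
$$H=H_n(V(\varphi)),\qquad K_j=\widetilde H_{n-1}(V(\varphi(y_j))).$$
The system $E=H_n(V(F))$ is the amalgamated sum over $H$ of the systems
$$E_j=H_n\big(V(\varphi),V(\varphi(y_j))\big).$$
Each of $C_j$, $K_j$ and $E_j$ depends only on $(\varphi,y_j)$.

Setting $y_j=j$ gives a section $B'\to X$. Along it, $F$ is close to $y^{a_0}\varpi^N+g$. Let $I=[1,a_0]$ and $J=[a_0+1,e]$, and divide $J$ into consecutive intervals $J_1,\dots,J_r$ of length $N$. The section lands in $B[I]\times\prod B[J_j]$.

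Its first component is $B'\to B_{\mathbf a}$, because near $y=0$ the polynomials $F$ and $\varphi$ differ by a unit and a change of coordinates. Its other components extend over the whole ball around $f_0$, so they are null-homotopic. At a base point on the section we may therefore identify $H=H[I]$ and $C_j=H[J_j]$.

### 4.3. The monodromy of one point

**Lemma 4.2.** *For every $\varphi\in B'$, the monodromy group of $E_j$ over $\mathbb C-S(\varphi)$ contains all the translations*
$$x\mapsto x+\langle\partial_jx,v\rangle\gamma,\qquad v\in K_j,\ \gamma\in H.$$

*Proof.* Write $K=K_j$ and $\partial=\partial_j$. We have $E_j=\bigoplus_{s\in S(\varphi)}\Theta_s$, where $\Theta_s$ is spanned by the thimbles at $s$. The map $\partial$ identifies $\Theta_s$ with the Milnor lattice $H_s$ of the singular fibre, which is a direct summand of $K$. The loop around $s$ acts by
$$c_s(x)=x+\mathrm{Var}_s\big(\langle\partial x,-\rangle|_{H_s}\big),$$
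where $\mathrm{Var}_s\colon H_s^*\to H_s\cong\Theta_s$ is an isomorphism.

The pairing $K\to H_s^*$ is onto. For $n\ge2$, this holds because $K$ is unimodular [Bri]. For $n=1$, a functional on $H_s$ extends to a function on the roots of $\varphi(y_j)$. By (3), one root is not involved in $H_s$, and its value can be adjusted to make the sum zero.

The thimbles of a block span a sublattice $\Theta$ which $\partial$ maps isomorphically onto $K$. Thus $E_j=H\oplus\Theta$. Loops in the block preserve $\Theta$, and they induce on $K$ the whole monodromy group of $g$. Each $c_s$ is therefore the product of such a loop and a translation $t_s\in\mathrm{Hom}(K,H)$, and $t_s$ lies in the monodromy group.

We have
$$\Theta_s=(c_s-1)\Theta\subset t_s(K)\oplus\Theta.$$
Since the $\Theta_s$ span $E_j$, the images of the $t_s$ span $H$.

The translations in the monodromy group form a module over the group ring of the monodromy group of $g$. The lattice $K$ has a basis of vanishing cycles whose Dynkin diagram is connected, with edges $\pm1$. Multiplying the operators $T_\delta-1$ along paths in the diagram shows that the group ring contains $x\mapsto\langle x,\delta\rangle\delta'$, for any basis vectors $\delta,\delta'$. The monodromy group thus contains all the translations $x\mapsto x+\langle\partial x,\delta\rangle t_s(\delta')$, and these generate the required subgroup. ∎

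### 4.4. A vanishing statement

The exponents in $\mathbf a$ are pairwise coprime, and so are those in $\mathbf e$. Hence $H$ and $H_{\mathbf e}$ are unimodular [Bri]. Put $W=(H\oplus C)^\perp$. By (4.1), it is dual to $\bigoplus K_j$ and has rank $r\mu$.

The eigenvalues of the monodromy of $g$ are primitive $N$th roots of unity. So each $C_j$ has a radical of rank $\mu$, and it follows that
$$W=\bigoplus_j\operatorname{rad}C_j\subset H[J].$$

We also have $q(W)=0$. This is clear for $n$ even. For $n$ odd, $q$ is linear on $\operatorname{rad}C_j$ and invariant under the automorphism $x_i\mapsto e^{2\pi\sqrt{-1}/a_i}x_i$. That automorphism is annihilated by the $N$th cyclotomic polynomial, whose value at $1$ is odd.

From now on we reduce these lattices modulo $\ell$. Put $A=H_{\mathbf e}\otimes R$ and $G=G_{\mathbf e}=G(A)$.

Let $P\subset G$ be the subgroup which preserves $C$, the submodules $H$ and $E_j$ of $E$, and the forms on the $K_j$. It contains the image of $\pi_1X$. Let $Q$ be the kernel of the action of $P$ on $E$. By Lemma 2.1(3),
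$$Q\subset G[J].\tag{4.2}$$

The group $P/Q$ has the abelian normal subgroup of translations
$$\mathrm{Hom}\Big(\bigoplus K_j,H\Big)=H\otimes W.$$
For $w\in W$ unimodular, $\gamma\otimes w$ is represented by $E(w,\gamma)$. Let $T_j\subset H\otimes W$ be the subgroup described in Lemma 4.2; it is normal in $P/Q$. Call a character of $H\otimes W$ *active* if it is nontrivial on at least $r-1$ of the $T_j$.

**Lemma 4.3.** *Let $\mathbb V$ be a representation of $P/Q$ in which only active characters occur. Then $H_i(X;\mathbb V\otimes L)=0$ for $i\le k$.*

*Proof.* The map $X\to B'$ is a submersion. By Poincaré duality and the Leray spectral sequence with compact supports, it suffices to prove the statement for each fibre $\mathrm{Conf}_r(Y)$, where $Y=\mathbb C-S(\varphi)$.

By (4.1), the monodromy of $E$ on the fibre factors through $\pi_1(Y)^r$. So $\mathbb V$ is a sum of external products of irreducible local systems on $Y$. By Lemma 4.2, at least $r-1$ factors in each product are nontrivial.

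By (4.1) again, the composition factors of $L$ on the fibre are external products with at most $u$ nontrivial factors. We are reduced to coefficients $F_1\boxtimes\dots\boxtimes F_r$ in which at least $r-1-u=2k+1$ of the $F_j$ are nontrivial and irreducible.

The Leray spectral sequence of $\mathrm{Conf}_r(Y)\subset Y^r$ has summands indexed by partitions of $\{1,\dots,r\}$ [Tot]. A part of size $b\ge2$ contributes degree at least $b-1\ge b/2$. A singleton $\{j\}$ contributes $H^*(Y;F_j)$, which lies in positive degrees when $F_j$ is nontrivial. So the cohomology lies in degrees at least $(2k+1)/2$. The same holds for the dual coefficients, which gives the statement in homology. ∎

**Proposition 4.4.** *The image of $M_{\mathbf c}$ in $M_{\mathbf e}$ is fixed by $G[I]$.*

*Proof.* Let $z$ lie in the image. By Lemma 4.1 it is fixed by $G[J]$, and hence by $Q$. We may therefore write $z=\sum_\chi z_\chi$, where $\chi$ runs over the characters of $H\otimes W$.

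*Step 1: $z_\chi=0$ for active $\chi$.* The class $z$ comes from $H_k(X;\mathbb C[P]\otimes L)$. Let $\pi\in\mathbb C[P]$ be the central idempotent which cuts out the representations of $P/Q$ with active characters. By Lemma 4.3, $H_k(X;\pi\mathbb C[P]\otimes L)=0$. So $\pi z=0$.

*Step 2: $z_\chi=0$ for all nontrivial $\chi$.* Choose a vanishing cycle $\delta_j\in K_j$, and define $w_j\in W$ by $\langle x,w_j\rangle=\langle\partial_jx,\delta_j\rangle$. Then $H\otimes w_j\subset T_j$.

The edge joining $J_j$ to $J_{j+1}$ maps isomorphically to both $K_j$ and $K_{j+1}$. Hence $H[J]\to\bigoplus_{j<r}K_j$ is onto. We can therefore choose $w_j^*\in H[J]$ with $\langle w_i,w_j^*\rangle=\delta_{ij}$ for $i,j<r$.

Suppose that $\chi$ is nontrivial, but trivial on $H\otimes w_j$ for some $j<r$. Then it is nontrivial on $H\otimes w'$ for some basis vector $w'$ of $W\cap(w_j^*)^\perp$. By Lemma 2.1(1) and (3), the element $\alpha=E(w',w_j^*)$ lies in $G[J]$. It fixes $H$ pointwise and preserves $W$. It sends $w_j$ to $w_j\pm w'$ and fixes the other $w_i$ with $i<r$.

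Since $\alpha z=z$ and $\alpha E(w,\gamma)\alpha^{-1}=E(\alpha w,\gamma)$, the element $\alpha$ permutes the components $z_\chi$. It replaces $\chi$ by a character which is nontrivial on $H\otimes w_j$ and is unchanged on $H\otimes w_i$ for the other $i<r$. After at most $r-1$ such moves we reach an active character. By Step 1, $z_\chi=0$.

*Step 3: conclusion.* By Step 2, the stabiliser of $z$ contains $E(w,\gamma)$ for $w=w_1$ and all $\gamma\in H$. Choose $w'\in H[J]$ with $q(w')=0$ and $\langle w,w'\rangle=1$. By Lemma 2.1(2), $w'$ is in the $G[J]$-orbit of $w$. So the stabiliser also contains $E(w',\gamma)$ for all $\gamma\in H$.

Let $\delta$ be a root of $H$. A suitable $E(w,\gamma)$ sends it to $\delta+w$. Then $E(w',-\delta)$ sends $\delta+w$ to a vector $w+bw'$ with $b\in R$, which is a root of $H[J]$. Thus $T_\delta$ is conjugate, by an element of the stabiliser, to an element of $G[J]$. So $T_\delta$ fixes $z$, and these elements generate $G[I]$. ∎

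### 4.5. Proof of Theorem B

We argue by induction on $k$. Take $c\ge a_*$ as in Proposition 3.3, and $\mathbf a,\mathbf e$ as above. Let $\mathbf d\ge\mathbf e$ have all its entries at least $c+a_*+u+3$. All these choices are independent of $\ell$.

By Proposition 4.4, the image of $M_{\mathbf c}$ in $M_{\mathbf d}$ is fixed by $G_{\mathbf a}$. We now raise the exponents one at a time from $a_j$ to $d_j$.

Suppose that the image is fixed by $G_{\mathbf b}$, and let $\mathbf b'$ be obtained from $\mathbf b$ by raising the $j$th exponent. Use the intervals of §2.1 for the variable $x_j$, so that $B_{\mathbf b}=B[1,a_j]$. The standard map from $B_{\mathbf c}$ is homotopic to one which factors through $B[1,c]$. Such a homotopy translates the image by an element of $G_{\mathbf b}$, so does not change it.

By Lemma 4.1, the image is also fixed by $G[c+1,d_j]$. By (G2), this group and $G[1,a_j]$ generate $G_{\mathbf b'}$. After $n+1$ steps, we find that the image is fixed by $G_{\mathbf d}$.

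Now let $\mathbb V$ be a representation without invariants. Tensoring with $\mathbb V$ over $G_{\mathbf d}$ shows that
$$H_k(B_{\mathbf c};\mathbb V\otimes L)\longrightarrow H_k(B_{\mathbf d};\mathbb V\otimes L)$$
is zero. By the dual of Proposition 3.3, this map is onto. So its target vanishes, and dualising proves the theorem. ∎

## 5. From singularities to projective hypersurfaces

### 5.1. Comparing discriminant complements

**Lemma 5.1.** *Let $Y$ be a complex manifold, $\Sigma\subset Y$ a hypersurface, and $F$ a local system on $Y-\Sigma$.*

1. *Let $Y_0\subset Y$ be a connected submanifold not contained in $\Sigma$. Suppose that, at points of $Y_0$ outside a closed analytic subset of codimension $\ge b$, the pair $(Y,\Sigma)$ is locally the product of $(Y_0,\Sigma\cap Y_0)$ with a ball. Then, near any point of $Y_0$, the complements of $\Sigma$ in $Y$ and in $Y_0$ have the same cohomology with coefficients in $F$ in degrees $<b-1$.*
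2. *Let $Y\to T$ be a vector bundle with a fibrewise $\mathbb C^\times$-action of positive weights preserving $\Sigma$, and suppose that $\Sigma$ contains no fibre. Suppose that $(Y,\Sigma)$ is locally trivial over $T$ outside a closed analytic subset meeting each fibre in codimension $\ge b$. Then, for $i<b-1$, the $i$th direct image of $F$ on $T$ is a local system with stalks $H^i(Y_t-\Sigma;F)$.*

*Proof.* Let $\mathcal K$ be the derived direct image of $F$ on $Y$.

(1) Consider the base change map from $\mathcal K|_{Y_0}$ to the direct image of $F|_{Y_0-\Sigma}$. After shifting by $\dim Y_0$, both complexes lie in ${}^pD^{\ge0}$, and so does the fibre of this map. The fibre is supported in codimension $\ge b$. Its stalks therefore vanish in unshifted degrees $<b$.

(2) The action identifies the direct image on $T$ with the restriction of $\mathcal K$ to the zero section. This is constructible, and (1) computes its stalks. To check local constancy we may pull back to a disc with coordinate $t$.

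The vanishing cycles $\phi_t\mathcal K$ are perverse after shifting by $\dim Y_0$, and are supported in codimension $\ge b$ in the fibre $Y_0$. Their stalk at the origin thus vanishes in degrees $<b$. By homogeneity, this stalk is the cone of the specialisation map from $\mathcal K_0$ to the cohomology of a nearby fibre. ∎

Let $Z_b$ be the closed locus of hypersurfaces whose total Tjurina number exceeds $b^{n+2}$, where we allow the value $\infty$.

**Lemma 5.2.** *For $d\gg b$, the locus $Z_b$ has codimension at least $b$, both in the space of forms of degree $d$ and in the space of polynomials of degree $d$ with a fixed smooth leading form. Outside $Z_b$, these spaces are versal deformations.*

*Proof.* A member of $Z_b$ has at least $b$ singular points, or a point of Milnor number greater than $b^{n+1}$. The first condition has codimension at least $b$.

The second condition defines a closed cone in a space of jets of singular germs. This cone meets the span of the forms $\sum_ix_i^m$, $2\le m\le b+1$, only at the origin. So it too has codimension at least $b$.

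Outside $Z_b$ the Tjurina algebra has bounded length, so polynomials of degree $<d$ surject onto it. ∎

### 5.2. Proof of the main theorem

Decompose the regular representation of the deck group. We must show that $H^k(U_d;F)=0$ for $d$ large, where $F=\mathbb V\otimes\mathbb H^{\otimes u}$ and $\mathbb V$ is a nontrivial irreducible representation of the deck group. We argue by induction on $k$, for all $u$ at once. Each lower bound imposed on $d$ will depend only on $n,k,u$.

Fix a hyperplane $D$. Let $U^\circ\subset U_d$ be the open subset where $V(s)$ is transverse to $D$, and let $\mathcal T=U_d-U^\circ$.

**Step 1: $H^k(U^\circ;F)=0$.** Let $Y$ be the space of polynomials of degree $d$ on $\mathbb C^{n+1}$ with smooth leading form. It is a vector bundle over the connected space $T$ of smooth leading forms, and $U^\circ$ is the complement of the discriminant in $Y$. By Lemma 5.2, Lemma 5.1(2) applies with $b=k+2$. It therefore suffices to prove vanishing in degrees $\le k$ on a single fibre.

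The fibre over the Fermat form is $\Lambda^\circ_{\mathbf d}$, with $\mathbf d=(d,\dots,d)$. On it, $\mathbb H$ is $(H_{\mathbf d}/\mathrm{rad})\otimes\mathbb C$. The monodromy on $H^n(V(s);\mathbb Z/\ell)$ is determined by the variation modulo $\ell$, so $\mathbb V$ is a representation of $G_{\mathbf d}$. By Lemma 5.1(1), we may replace $\Lambda^\circ_{\mathbf d}$ by $B_{\mathbf d}$ in degrees $\le k$.

It remains to see that $\mathbb V$ has no invariants on this fibre. By Lemma 5.1(2) in degree zero, the invariants are preserved by $\pi_1U^\circ$, which surjects onto $\pi_1U_d$. If they were nonzero, they would be all of $\mathbb V$, and a meridian of the discriminant would act trivially. This is impossible, because the conjugates of a meridian generate $\pi_1U_d$. Theorem B now applies.

**Step 2: prescribed tangent hyperplanes.** Let $1\le j\le k$. Let $T$ now be the space of $j$ distinct points of $\mathbb P^{n+1}$, each equipped with a hyperplane through it. This space is simply connected. Let $Y\to T$ be the vector bundle of forms which vanish at the points and whose differentials vanish on the hyperplanes. We claim that
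$$H^i(Y_t-\Sigma;F)=0\qquad\text{for all } t\in T\text{ and } i\le k-2.\tag{5.1}$$

The space $Y-\Sigma$ is the bundle over $U_d$ with fibre $\mathrm{Conf}_j(V(s))$. By [Tot], the composition factors of $H^i(\mathrm{Conf}_j(V(s));\mathbb C)$ occur in the semisimple local systems $\mathbb H^{\otimes v}$ with $v\le i$. The inductive hypothesis and the Leray spectral sequence give $H^i(Y-\Sigma;F)=0$ for $i\le k-2$.

We next check that Lemma 5.1(2) applies. Take $b'=k+2+k(n+1)$. Then $Z_{b'}$ has codimension at least $k+2$ in each $Y_t$.

Near a point $(t,s)$ outside $Z_{b'}$, choose coordinates and trivialisations of $\mathcal O(d)$ around the marked points, depending holomorphically on $t$, in which the points and tangent hyperplanes are constant. The derivatives of the equation in the directions of $T$ then lie in the ideal $\mathfrak a$ which expresses the tangency conditions. Let $\mathfrak j$ be the Tjurina ideal of $s$. For $d$ large, $Y_t$ surjects onto $\mathfrak a/\mathfrak a\mathfrak j$.

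By Nakayama's lemma, every vector field on $T$ lifts near $(t,s)$ to a vector field on $Y$ along which the derivative of the equation lies in the relative Tjurina ideal. Such vector fields are tangent to $\Sigma$, and their flows give the local triviality.

The direct images on $T$ in degrees $\le k-2$ are therefore local systems, and they are constant because $T$ is simply connected. The lowest nonzero one would survive to $H^*(Y-\Sigma;F)$. This proves (5.1).

**Step 3: removing the transversality condition.** By Step 1, it remains to prove that $H^k_{\mathcal T}(U_d;F)=0$. This is clear for $k=0$, so let $k\ge1$. Put $M=\dim U_d$. The group in question is dual to $H_c^{2M-k}(\mathcal T;F^\vee)$.

Let $\mathcal T_j$ be the space of $s\in U_d$ together with $j$ distinct ordered points at which $V(s)$ is tangent to $D$. For $j\le k$, it is smooth of dimension $M-j$. It is obtained by pulling back the family $Y-\Sigma\to T$ of Step 2 to $\mathrm{Conf}_j(D)$. By (5.1) and Lemma 5.1(2),
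$$H^i(\mathcal T_j;F)=0\qquad\text{for } i\le k-2.$$

A smooth hypersurface of degree at least $2$ is tangent to $D$ at finitely many points. As in Vassiliev's method, we therefore have an inclusion–exclusion resolution
$$0\to\mathbb C_{\mathcal T}\to\mathcal S_1\to\mathcal S_2\to\cdots,$$
where the stalk of $\mathcal S_j$ is the $j$th exterior power of the space of functions on the set of tangency points. The group $H_c^*(\mathcal T;\mathcal S_j\otimes F^\vee)$ is the sign summand of $H^*_c(\mathcal T_j;F^\vee)$.

For $j<k$, the contribution of $\mathcal S_j$ to degree $2M-k$ is thus dual to a summand of $H^{k-j-1}(\mathcal T_j;F)$, which vanishes. The terms with $j\ge k$ can be replaced by a single sheaf, placed in degree $k-1$ and supported in dimension at most $M-k$. This sheaf contributes only to degrees at most $2M-k-1$.

Hence $H^k_{\mathcal T}(U_d;F)=0$, and Theorem A follows. ∎
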